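\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\title[Cap discrepancy of Hecke points]{Almost everywhere improvement of the cap discrepancy of Hecke points on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lubotzky, Phillips and Sarnak showed in 1986 that $N$ Hecke points on the two-sphere have spherical cap discrepancy $O(N^{-1/3}(\log N)^{2/3})$. We lower this to $O(N^{-3/8+\epsilon})$ for almost every starting point, uniformly over all caps. More generally, if a probability measure on $\mathrm{SO}(3)$ acts with norm $\delta$ on functions of mean zero, then the discrepancy of its orbits is $O(\delta^{3/4-\epsilon})$ in $L^2$. We also prove that the exponent $3/4$ is best possible.
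\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setting}

A classical way to distribute points on the sphere $S^2$ is to apply a large family of rotations to one starting point. The best understood families are those which Lubotzky, Phillips and Sarnak \cite{LPS1,LPS2} attached to Hecke operators. Counting the resulting points in a spherical cap is a compact counterpart of the hyperbolic circle problem.

Let $G=\mathrm{SO}(3)$, let $\sigma$ be the invariant probability measure on $S^2$, and let $C(y,r)$ be the closed cap with centre $y$ and geodesic radius $r$. For a probability measure $\mu$ on $G$ put
\[
T_\mu f(x)=\int_G f(gx)\,d\mu(g),
\]
and let $\delta(\mu)$ be the norm of $T_\mu$ on the functions of mean zero in $L^2(S^2)$. The cap discrepancy of the orbit of $x\in S^2$ is
\[
D_\mu(x)=\sup_{y\in S^2,\ 0\le r\le\pi}\big|T_\mu\one_{C(y,r)}(x)-\sigma(C(y,r))\big|.
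\]

Fix a prime $p\equiv1\pmod 4$. There are $p+1$ integer quaternions of norm $p$ whose real part is odd and positive. The rotations which they define come in inverse pairs and generate a free group of rank $(p+1)/2$. Let $\Gamma_k$ be the set of reduced words of length at most $k$, let $N=\#\Gamma_k\asymp p^k$, and let $\mu_k$ be the uniform measure on $\Gamma_k$. The points $\gamma x$, $\gamma\in\Gamma_k$, are the \emph{Hecke points} with starting point $x$. We write $D_k=D_{\mu_k}$. Everything below holds equally for words of length exactly $k$.

Using Deligne's bound for the coefficients of holomorphic cusp forms, Lubotzky, Phillips and Sarnak proved the following.

\begin{theorem}[Lubotzky--Phillips--Sarnak \cite{LPS1,LPS2}]\label{thm:LPS}
As $k\to\infty$ we have
\begin{equation}\label{eq:ramanujan}
\delta(\mu_k)\ll_p N^{-1/2}\log N
\end{equation}
and, uniformly in $x$,
\begin{equation}\label{eq:LPS}
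D_k(x)\ll_p N^{-1/3}(\log N)^{2/3}.
\end{equation}
\end{theorem}

\begin{remark}
The conjectured bound is $N^{-1/2+\epsilon}$, see \cite[Conjecture 2.4 and Theorem 2.5]{LPS1} and the accounts in \cite{BG,Hum}. The norm in \eqref{eq:ramanujan} was computed exactly by Pinochet Lobos and Pittet \cite{PP}, so nothing can be gained there. The passage to \eqref{eq:LPS} is an inequality of Erd\H os--Tur\'an type, $D_\mu(x)\ll\delta(\mu)^{2/3}$; see \cite{CGT} for inequalities of this kind on compact manifolds. To our knowledge the exponent $1/3$ has not been improved for any starting point.
\end{remark}

\begin{remark}
The bound \eqref{eq:LPS} corresponds to Selberg's exponent $2/3$ in the hyperbolic circle problem. For that problem and its relatives, better error terms are known for almost every pair of points \cite{CD,CDK,Vos}. In those results both points are fixed and the estimate is uniform in the radius. In the discrepancy $D_k(x)$ the centre of the cap is free as well, and may depend on $x$ and $k$.
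\end{remark}

\subsection{Results}

Our main result improves \eqref{eq:LPS} by a power of $N$ for almost every starting point.

\begin{theorem}\label{thm:main}
There is a set $B_p\subset S^2$ of full measure such that, for every $x\in B_p$ and every $\epsilon>0$,
\[
D_k(x)=O_{p,x,\epsilon}\big(N^{-3/8+\epsilon}\big)
\]
as $k\to\infty$. Equivalently, uniformly over all caps $C$,
\[
\#\{\gamma\in\Gamma_k:\gamma x\in C\}=\sigma(C)N+O_{p,x,\epsilon}\big(N^{5/8+\epsilon}\big).
\]
Moreover, for $1/3\le\vartheta<3/8$, the set of $x$ such that $D_k(x)>N^{-\vartheta}$ for infinitely many $k$ has Hausdorff dimension at most $4-3/(4\vartheta)$.
\end{theorem}

In particular, the starting points with no power saving over \eqref{eq:LPS} form a set of dimension at most $7/4$. The only arithmetic input is \eqref{eq:ramanujan}. Theorem \ref{thm:main} is a consequence of the following maximal inequality.

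\begin{theorem}\label{thm:general}
For every probability measure $\mu$ on $\mathrm{SO}(3)$ and every $\epsilon\in(0,3/4)$,
\[
\|D_\mu\|_{L^2(S^2)}\ll_\epsilon\delta(\mu)^{3/4-\epsilon}.
\]
\end{theorem}

The next result shows that this exponent is optimal, and that in this generality an exceptional set of starting points is unavoidable.

\begin{theorem}\label{thm:omega}
\begin{enumerate}
\item[(a)] There are probability measures $\mu$ with $\delta(\mu)>0$ arbitrarily small and $D_\mu(x)\gg\delta(\mu)^{3/4}$ for every $x\in S^2$.
\item[(b)] There are probability measures $\mu$ with $\delta(\mu)>0$ arbitrarily small and $D_\mu(x)\gg\delta(\mu)^{2/3}$ for some $x\in S^2$.
\end{enumerate}
\end{theorem}

This determines how much cap equidistribution a spectral gap implies: the exponent is $2/3$ for the worst orbit and $3/4$ for a typical one.

\begin{remark}
We do not prove the conjectured bound $N^{-1/2+\epsilon}$, and we do not exhibit a point of $B_p$. By Theorem \ref{thm:omega}, going beyond $3/8$ almost everywhere, or beyond $1/3$ everywhere, requires more information about $\mu_k$ than the size of $\delta(\mu_k)$.
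\end{remark}

\begin{remark}
Theorem \ref{thm:general} applies to the convolution powers of any $\mu$ with $\delta(\mu)<1$, such as the algebraic examples of Bourgain and Gamburd \cite{BoGa}. The proof of Theorem \ref{thm:main} then gives $D_{\mu^{*k}}(x)\ll_{\mu,x,\epsilon}\delta(\mu)^{(3/4-\epsilon)k}$ for almost every $x$.
\end{remark}

\subsection{Strategy of the proof}

We prove a maximal estimate for each dyadic piece of the spectrum and conclude with the Borel--Cantelli lemma. This scheme is used for hyperbolic counting problems in \cite{CD,CDK}; an earlier form of it is due to Schmidt \cite{Sch}.

The spectral gap bounds the contribution of the frequencies $\ell\asymp L$ by $\delta L^{1/2}$. This is acceptable up to $H=\delta^{-1/2}$. For larger $L$ we need to save a factor $(H/L)^{1/2}$, and this comes from the positivity of $\mu$.

We split $\mu$ into a part with bounded density at scale $1/H$ and a concentrated part. For most $x$ the concentrated part gives little mass to every thin annulus. We then write the frequency $L$ piece of a cap as an average of Gaussian beams. This reduces the supremum over all caps to the fourth moment of a wave on $S^2$. In conformal coordinates the beams become wave packets for the light cone in $\R^3$, and we apply the wave envelope estimate of Guth, Wang and Zhang \cite{GWZ}. The density bound controls the energy in narrow envelopes, and the spectral gap controls it in wide ones. The device of removing bad wave packets before applying such an estimate is familiar from \cite{GIOW,GM}.

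\section{Background material}

\subsection{Notation}

We write $m$ for the Haar probability measure on $G$. The distance between $g,g'\in G$ is the rotation angle of $g^{-1}g'$. It is bi-invariant and bounds $d(gx,g'x)$ for all $x\in S^2$. The dot product on $\C^3$ is bilinear, and $\T=\R/2\pi\mathbb Z$.

Until the end of Section \ref{sec:max}, $\mu$ is a probability measure with $\delta(\mu)\le\delta$, and
\begin{equation}\label{eq:parameters}
H=\delta^{-1/2},\qquad H\le L\le H^2,\qquad \lambda=L^\eta.
\end{equation}
Here $\eta>0$ is small and fixed, and $\delta>0$ is sufficiently small in terms of $\eta$. The letters $C,C_0,C_1,\dots$ denote absolute constants. We write $A\lessapprox B$ if $A\ll_\eta\lambda^CB$. A quantity is \emph{negligible} if it is $O_{A,\eta}(L^{-A})$ for every $A$.

\subsection{Spherical harmonics and the transform of a cap}

Let $\cH_\ell$ be the space of spherical harmonics of degree $\ell$. These spaces are preserved by $T_\mu$ and exhaust the irreducible representations of $G$. Hence
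\begin{equation}\label{eq:gapG}
\|\mu*f\|_{L^2(G)}\le\delta\|f\|_{L^2(G)}\qquad\text{if }\int f\,dm=0.
\end{equation}
Let $P_\ell$ be the Legendre polynomial and $Z_{\ell,y}(x)=(2\ell+1)^{1/2}P_\ell(x\cdot y)$, a unit vector of $\cH_\ell$. By the addition theorem,
\begin{equation}\label{eq:K}
K_\ell(x,y):=\int_GP_\ell(gx\cdot y)\,d\mu(g)=\langle T_\mu Z_{\ell,y},Z_{\ell,x}\rangle.
\end{equation}
Thus $|K_\ell|\le\delta$ for $\ell\ge1$. In $L^2(S^2)$ we have
\[
\one_{C(y,r)}(x)=\sum_{\ell\ge0}c_\ell(r)P_\ell(x\cdot y),\qquad
c_\ell(r)=\Big(\ell+\frac12\Big)\int_0^rP_\ell(\cos u)\sin u\,du.
\]

\begin{lemma}\label{lem:cap}
Uniformly for $0\le r\le\pi$ we have $c_\ell'(r)\ll(\ell+1)^{1/2}$ and, for $\ell\ge1$,
\[
c_\ell(r)=\Big(\frac{2\sin r}{\pi\ell}\Big)^{1/2}\cos\Big(\big(\ell+\tfrac12\big)r-\frac{3\pi}4\Big)+O(\ell^{-1}).
\]
\end{lemma}

\begin{proof}
The first bound follows from $(\sin r)^{1/2}P_\ell(\cos r)\ll(\ell+1)^{-1/2}$, see \cite[Theorem 7.3.3]{Sz}. In terms of Jacobi polynomials,
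\[
c_\ell(r)=\frac{2\ell+1}{4\ell}\sin^2r\;P^{(1,1)}_{\ell-1}(\cos r).
\]
If $\sin r\ge1/\ell$, then \cite[Theorem 8.21.13]{Sz} gives the stated main term with error $O(\ell^{-3/2}(\sin r)^{-1/2})$. If $\sin r<1/\ell$, then the main term is $O(1/\ell)$, and so is $c_\ell(r)$ because $|P^{(1,1)}_{\ell-1}|\le\ell$.
\end{proof}

\subsection{Gaussian beams}

Let
\[
\cZ=\{\zeta=u+iv:\ u,v\in\R^3\text{ orthonormal}\}.
\]
The group $G$ acts simply transitively on $\cZ$. The invariant probability measure $d\zeta$ is also invariant under $\zeta\mapsto e^{is}\zeta$. We have $\zeta\cdot\zeta=0$ and $|x\cdot\zeta|\le1$ on $S^2$. The function $x\mapsto(x\cdot\zeta)^\ell$ lies in $\cH_\ell$, and
\begin{equation}\label{eq:beamnorm}
\int_{S^2}|x\cdot\zeta|^{2\ell}\,d\sigma(x)=\int_0^1(1-t^2)^\ell\,dt\ll\ell^{-1/2}.
\end{equation}
Laplace's integral for the Legendre polynomial reads
\begin{equation}\label{eq:laplace}
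P_\ell(x\cdot y)=\int\big(x\cdot(y+iv)\big)^\ell\,dv,
\end{equation}
where $dv$ is the uniform probability measure on the unit vectors orthogonal to $y$.

Fix a smooth $\chi$ supported in $[1/2,2]$ such that
\begin{equation}\label{eq:dyadic}
\ell^{-1/2}=\sum_{j\ge0}2^{-j/2}\chi(\ell/2^j)\qquad(\ell\ge1).
\end{equation}
Define
\[
\Phi(z)=\sum_\ell\chi(\ell/L)z^\ell,\qquad W(x,\zeta)=\int_G\Phi(gx\cdot\zeta)\,d\mu(g).
\]
Multiplication by $1-z$ replaces the coefficients of a polynomial by their differences. Therefore, for all $j,A\ge0$,
\begin{equation}\label{eq:Phi}
\Phi^{(j)}(z)\ll_{j,A}L^{j+1}(1+L|1-z|)^{-A}\qquad(|z|\le1).
\end{equation}
The same holds with any fixed function in $C_c^\infty(0,\infty)$ in place of $\chi$. Finally put $\varrho(\zeta,\zeta')=|1-\tfrac12\zeta\cdot\overline{\zeta'}|$.

\begin{lemma}\label{lem:reproducing}
If $h\ge\lambda/L$, then up to a negligible error
\[
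|W(x,\zeta)|\ll L^2\int_{\varrho(\zeta,\zeta')\le h}|W(x,\zeta')|\,d\zeta'.
\]
\end{lemma}

\begin{proof}
The invariant inner product on $\cH_\ell$ is unique up to a scalar, so it is proportional to the one induced from $(\C^3)^{\otimes\ell}$. After normalization, the functions $(x\cdot\zeta)^\ell$ and $(x\cdot\zeta')^\ell$ therefore have inner product $(\frac12\zeta\cdot\overline{\zeta'})^\ell$. Schur orthogonality gives
\[
(x\cdot\zeta)^\ell=(2\ell+1)\int_\cZ\big(\tfrac12\zeta\cdot\overline{\zeta'}\big)^\ell(x\cdot\zeta')^\ell\,d\zeta'.
\]
Choose $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$. Then $W(x,\cdot)$ is reproduced by the kernel $\sum_\ell(2\ell+1)\tilde\chi(\ell/L)(\frac12\zeta\cdot\overline{\zeta'})^\ell$. By \eqref{eq:Phi} this kernel is $O_A(L^2(1+L\varrho)^{-A})$, and $W\ll L$.
\end{proof}

\begin{lemma}\label{lem:geometry}
Let $h>0$, $x,y\in S^2$ and $\zeta\in\cZ$.
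\begin{enumerate}
\item[(i)] The set $\{\zeta':\varrho(\zeta,\zeta')\le h\}$ has diameter $O(h^{1/2})$ and measure $O(h^2)$.
\item[(ii)] If $\varrho(\zeta,\zeta')\le h$ and $|1-x\cdot\zeta'|\le h$, then $|1-x\cdot\zeta|\ll h$.
\item[(iii)] Let $0<|t|<\pi$. The set of unit vectors $v\perp y$ with $|1-e^{it}x\cdot(y+iv)|\le h$ has measure $O((h/|\sin t|)^{1/2})$. It is empty unless $\big|d(x,y)-|t|\big|\le\pi h/|\sin t|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\zeta-\zeta'|^2\le4\varrho(\zeta,\zeta')$. So the image of the set in the surface $\cZ/\T$ has measure $O(h)$. The set meets each circle $\{e^{is}\zeta'\}$ in measure $O(h)$.

(ii) Put $\Delta=\zeta-\zeta'$ and $u'=\frac12(\zeta'+\overline{\zeta'})$. Then $|\Delta|^2\le4h$ and $|x-u'|^2=2\,\mathrm{Re}(1-x\cdot\zeta')\le2h$. Hence $x\cdot\Delta=u'\cdot\Delta+O(h)$. Both $\overline{\zeta'}\cdot\Delta=\zeta\cdot\overline{\zeta'}-2$ and $\zeta'\cdot\Delta=-\frac12\Delta\cdot\Delta$ are $O(h)$.

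(iii) Put $r=d(x,y)$. Then $x\cdot(y+iv)=\cos r+i\sin r\cos\phi$, where the angle $\phi$ parametrizes $v$. The condition implies
\[
|\cos t-\cos r|\le h,\qquad|\sin t+\sin r\cos\phi|\le h.
\]
By concavity $2\sin\frac{r+|t|}2\ge|\sin t|$, so the first inequality gives the last assertion. For the measure we may assume $|\sin t|\ge2h$. The second inequality then forces $\sin r\ge\frac12|\sin t|$ and confines $\cos\phi$ to an interval of length at most $4h/|\sin t|$.
\end{proof}

\subsection{The wave envelope estimate}

For a unit vector $\omega\in\R^2$ and $0<\alpha\le1$ put
\[
e_1(\omega)=(\omega,1),\qquad e_2(\omega)=(\omega^\perp,0),\qquad e_3(\omega)=(\omega,-1),
\]
\[
U(\omega,\alpha)=\Big\{\sum_ia_ie_i(\omega):\ |a_1|\le1,\ |a_2|\le\alpha,\ |a_3|\le\alpha^2\Big\}.
\]
Expanding one frame in another shows that, for $A\ge1$,
\begin{equation}\label{eq:boxes}
U(\omega',\alpha')\subset CA^2\,U(\omega,\alpha)\qquad\text{if }\alpha'\le\alpha\text{ and }|\omega-\omega'|\le A\alpha.
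\end{equation}

Let $R\ge1$. Cover the $R^{-1}$-neighbourhood of the cone $\{te_3(\omega):\frac12\le t\le1,\ |\omega|=1\}$ by boundedly overlapping boxes $\theta$, with sides $\asymp R^{-1},R^{-1/2},1$ along $e_1(\omega_\theta),e_2(\omega_\theta),e_3(\omega_\theta)$. For each dyadic $\alpha\in[R^{-1/2},1]$, group the $\theta$ into disjoint families $\tau$, corresponding to arcs of length $\asymp\alpha$ with centres $\omega_\tau$. For each $\tau$, tile $\R^3$ by translates $U$ of $R\,U(\omega_\tau,\alpha)$. These tiles are the \emph{envelopes}.

\begin{theorem}[Guth--Wang--Zhang {\cite[Theorem 1.3]{GWZ}}]\label{thm:GWZ}
Let $f=\sum_\theta f_\theta$, where $\widehat{f_\theta}$ is supported in $\theta$. Then for every $\epsilon>0$
\[
\|f\|_4^4\ll_\epsilon R^\epsilon\sum_\alpha\sum_\tau\sum_U\frac{\mathcal E(U)^2}{|U|},\qquad\text{where }\ \mathcal E(U)=\int_U\sum_{\theta\in\tau}|f_\theta|^2.
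\]
\end{theorem}

For each $\alpha$ the energies $\mathcal E(U)$ add up to $\sum_\theta\|f_\theta\|_2^2$. Hence
\begin{equation}\label{eq:GWZ}
\|f\|_4^4\ll_\epsilon R^\epsilon\Big(\sup_{\alpha,\tau,U}\frac{\mathcal E(U)}{|U|}\Big)\sum_\theta\|f_\theta\|_2^2.
\end{equation}
This inequality is unchanged if the boxes $\theta$ are dilated by a real number $\Lambda\ne0$ and the envelopes by $1/\Lambda$.

\section{The concentrated part of the measure}

The spectral gap limits how much of $\mu$ can have large density at scale $1/H$. The next statement shows that this part hardly meets any thin annulus, for most starting points.

\begin{proposition}\label{prop:split}
There are a decomposition $\mu=\mu^\flat+\mu^\sharp$ into positive measures and a function $M\in L^2(S^2)$ with the following properties.
\begin{enumerate}
\item[(i)] Every ball of radius $1/H$ in $G$ has $\mu^\flat$-measure $O(H^{-3})$.
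\item[(ii)] For all $x,y\in S^2$ and all $r$,
\[
\mu^\sharp\{g:|d(gx,y)-r|\le1/H\}\le M(x).
\]
\item[(iii)] $\|M\|_2\ll\delta^{3/4}(\log H)^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the closed ball of radius $1/H$ about the identity. Partition $G$ into Borel cells $Q$ of diameter at most $1/H$ with $m(Q)\asymp H^{-3}$. Call $Q$ heavy if $\mu(Q)\ge2m(B)$. Let $\mu^\sharp$ be the restriction of $\mu$ to the heavy cells and $\mu^\flat=\mu-\mu^\sharp$. Then (i) holds.

Put $\phi=\mu*\one_B/m(B)$. On a heavy cell we have $\phi\ge\mu(Q)/m(B)\ge2$, so $\phi-1\gg\mu(Q)/m(Q)$ there. By \eqref{eq:gapG}, the function $f=\sum_{Q\text{ heavy}}\mu(Q)m(Q)^{-1}\one_Q$ satisfies
\[
\|f\|_2\ll\|\phi-1\|_2\ll\delta H^{3/2}.
\]

Let $T_f$ be the operator attached to the measure $f\,dm$, and let $T_{f,\ell}$ be its restriction to $\cH_\ell$. The measure in (ii) is at most $T_f\one_{\mathcal A}(x)$, where $\mathcal A$ is the annulus $|d(\cdot,y)-r|\le2/H$. By Lemma \ref{lem:cap}, the Legendre coefficients of $\one_{\mathcal A}$ are bounded by
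\[
b_\ell=C\min\big((\ell+1)^{1/2}H^{-1},(\ell+1)^{-1/2}\big).
\]
Since $f\in L^2(G)$, we may integrate term by term. By \eqref{eq:K}, assertion (ii) holds with
\[
M(x)=\sum_{\ell\ge0}b_\ell\,\|T_{f,\ell}^*Z_{\ell,x}\|_2.
\]
The mean square in $x$ of $\|T^*_{f,\ell}Z_{\ell,x}\|_2$ equals $\|T_{f,\ell}\|_{\rm HS}^2/(2\ell+1)$. Plancherel's formula on $G$ reads $\sum_\ell(2\ell+1)\|T_{f,\ell}\|^2_{\rm HS}=\|f\|_2^2$. By the inequalities of Minkowski and Cauchy--Schwarz,
\[
\|M\|_2\le\Big(\sum_\ell\frac{b_\ell^2}{(2\ell+1)^2}\Big)^{1/2}\|f\|_2\ll\frac{(\log H)^{1/2}}H\,\delta H^{3/2}.
\]
This is (iii).
\end{proof}

\section{Gaussian beams in flat coordinates}

The function $(x,s)\mapsto\Phi(e^{is}x\cdot\zeta)$ is concentrated along a light ray in $S^2\times\T$. We straighten all these rays at once by the usual conformal compactification of Minkowski space.

For $Y=(X,T)\in\R^2\times\R$ put $q(Y)=|X|^2-T^2$ and
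\[
\iota(Y)=\Big(X,\frac{1-q(Y)}2\,;\ \frac{1+q(Y)}2,T\Big)\in\R^3\times\R^2.
\]
Give $\R^3\times\R^2$ the form $[(a;a'),(b;b')]=a\cdot b-a'\cdot b'$. A direct computation gives
\begin{equation}\label{eq:iota}
[\iota(Y),\iota(Y')]=-\tfrac12q(Y-Y').
\end{equation}
The image of $\iota$ is the set of null vectors in the affine hyperplane $a_3+a_1'=1$. So we can write
\[
\iota(Y)=\Omega\cdot(x;\cos s,\sin s),\qquad\Omega>0,\quad(x,s)\in S^2\times\T.
\]
The map $Y\mapsto(x,s)$ is a diffeomorphism from $\R^3$ onto $\{x_3+\cos s>0\}$, with inverse $Y=(x_1,x_2,\sin s)/(x_3+\cos s)$. Put
\[
z_\zeta(Y)=e^{is}x\cdot\zeta,
\]
and let $B_j$ be the closed ball $|Y|\le j$.

\begin{lemma}\label{lem:flat}
There is a Borel set $\cZ_0\subset\cZ$, and for each $\zeta\in\cZ_0$ a unit vector $\omega_\zeta$ and a point $Y_\zeta=(X_\zeta,0)\in B_6$, such that the following hold uniformly in $\zeta$.
\begin{enumerate}
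\item[(i)] If $\zeta\notin\cZ_0$, then $|1-z_\zeta|\gg1$ on $B_2$.
\item[(ii)] If $\zeta\in\cZ_0$ and $Y=Y_\zeta+\sum_ia_ie_i(\omega_\zeta)\in B_2$, then
\[
1-z_\zeta(Y)=m_2(Y)a_2^2+m_3(Y)a_3,\qquad|1-z_\zeta(Y)|\asymp a_2^2+|a_3|,
\]
where $m_2,m_3$ and each of their derivatives are bounded on $B_2$.
\item[(iii)] On $\cZ_0$, the point $\zeta$ is a Lipschitz function of $(\omega_\zeta,X_\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\zeta=u+iv$ let $n_1=(u;1,0)$ and $n_2=(-v;0,1)$. They span a plane $\Pi$ on which the form vanishes, and
\begin{equation}\label{eq:oneminusz}
1-z_\zeta(Y)=e^{is}\Omega^{-1}\big(-[\iota(Y),n_1]+i[\iota(Y),n_2]\big).
\end{equation}
We also have
\begin{equation}\label{eq:realpart}
2\,\mathrm{Re}(1-e^{is}x\cdot\zeta)=|x-(u\cos s-v\sin s)|^2.
\end{equation}
Thus $z_\zeta(Y)=1$ exactly when $\iota(Y)\in\Pi$. The plane $\Pi$ meets the hyperplane $a_3+a_1'=1$ in a line or not at all, and $Y$ is a linear function of $\iota(Y)$. Hence $\{z_\zeta=1\}$ is empty or a straight line. By \eqref{eq:iota} such a line has a direction $e_1(\omega_\zeta)$.

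Let $\cZ_0$ be the set of $\zeta$ whose line meets $B_3$, and let $Y_\zeta$ be the point of the line with $T=0$. The image of $B_2$ in $S^2\times\T$ has positive distance from the complement of the image of $B_3$. So (i) follows from \eqref{eq:realpart}.

For $\zeta\in\cZ_0$, the vectors $\iota(Y_\zeta)$ and $\iota(Y_\zeta+e_1)$ are bounded, lie in the hyperplane above, and are at distance at least $1$. They form a basis of $\Pi$, related to $n_1,n_2$ by a bounded matrix with bounded inverse. By \eqref{eq:iota}, their pairings with $\iota(Y)$ are
\[
-\tfrac12(a_2^2+4a_1a_3)\qquad\text{and}\qquad-\tfrac12(a_2^2+4a_1a_3)+2a_3.
\]
Since $a_1$ is bounded, \eqref{eq:oneminusz} gives (ii).

For any $(\omega,X)$, the vectors $\iota(X,0)$ and $\iota((X,0)+e_1(\omega))$ span a plane on which the form vanishes. Such a plane projects isomorphically onto the factor $\R^2$. Its elements over $(1,0)$ and $(0,1)$ depend smoothly on $(\omega,X)$. For $(\omega,X)=(\omega_\zeta,X_\zeta)$ they are $n_1$ and $n_2$, which proves (iii).
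\end{proof}

Fix a smooth cutoff $\beta$, equal to $1$ on $B_1$ and supported in $B_2$. Put $\varphi_\zeta=\beta\,\Phi(z_\zeta)$ and
\[
\Xi(\omega)=\big\{\xi:\ |\xi\cdot e_1(\omega)|\le\lambda,\ \ |\xi\cdot e_2(\omega)|\le\lambda L^{1/2},\ \ L/\lambda\le|\xi|\le\lambda L\big\}.
\]

\begin{lemma}\label{lem:packet}
If $\zeta\notin\cZ_0$, then $\|\widehat{\varphi_\zeta}\|_1$ is negligible. If $\zeta\in\cZ_0$, then $\varphi_\zeta$ is $O(L)$ everywhere and negligible outside $Y_\zeta+\lambda U(\omega_\zeta,L^{-1/2})$. Moreover, the integral of $|\widehat{\varphi_\zeta}|$ over the complement of $\Xi(\omega_\zeta)$ is negligible.
\end{lemma}

\begin{proof}
For $\zeta\notin\cZ_0$, all derivatives of $\varphi_\zeta$ are negligible by \eqref{eq:Phi} and Lemma \ref{lem:flat}(i).

For $\zeta\in\cZ_0$ use the variables $\tilde a=(a_1,L^{1/2}a_2,La_3)$. By Lemma \ref{lem:flat}(ii), on $B_2$ the function $L(1-z_\zeta)$ has modulus $\asymp\tilde a_2^2+|\tilde a_3|$, and each of its derivatives in $\tilde a$ is $O(1+|\tilde a|^2)$. By \eqref{eq:Phi} and the chain rule, $L^{-1}\varphi_\zeta$ is a Schwartz function of $\tilde a$ with uniformly bounded seminorms. This gives the spatial assertions, and also
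\[
\widehat{\varphi_\zeta}(\xi)\ll_A\big(1+|\xi\cdot e_1|+L^{-1/2}|\xi\cdot e_2|+L^{-1}|\xi\cdot e_3|\big)^{-A}.
\]

It remains to treat $|\xi|<L/\lambda$. Let $\Phi_A$ be defined like $\Phi$, with $u^{-A}\chi(u)$ in place of $\chi(u)$. Then $\Phi(z_\zeta)=(-iL^{-1}\partial_s)^A\Phi_A(z_\zeta)$, and $\partial_s$ is a smooth vector field in the coordinates $Y$. Integration by parts gives $\widehat{\varphi_\zeta}(\xi)\ll_AL\big((1+|\xi|)/L\big)^A$, which is negligible in this range.
\end{proof}

Finally we count the beams which run through a given box. For $Y\in\R^3$ and $L^{-1/2}\le\alpha\le1$ put
\[
S_C(Y,\omega,\alpha)=\big\{\zeta\in\cZ_0:\ |\omega_\zeta-\omega|\le\lambda^C\alpha,\ \ Y_\zeta\in Y+\lambda^CU(\omega,\alpha)\big\}.
\]

\begin{lemma}\label{lem:mass}
Let $\nu^\flat$ be a measure on $\cZ$ which gives mass $O(H^{-3})$ to every ball of radius $1/H$. Then
\[
\nu^\flat\big(S_C(Y,\omega,\alpha)\big)\lessapprox\alpha^4+\alpha^2H^{-1}.
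\]
\end{lemma}

\begin{proof}
Write $Y=(X,T)$ and $Y_\zeta-Y=\sum_ia_ie_i(\omega)$. Then $a_1-a_3=-T$, so
\[
(X_\zeta-X)\cdot\omega=-T+2a_3,\qquad(X_\zeta-X)\cdot\omega^\perp=a_2.
\]
Thus $(\omega_\zeta,X_\zeta)$ lies in a box with sides $\lessapprox\alpha,\alpha,\alpha^2$. By \eqref{eq:parameters} we have $\alpha\ge1/H$. The box is therefore covered by $\lessapprox(\alpha H)^2(\alpha^2H+1)$ cubes of side $1/H$. By Lemma \ref{lem:flat}(iii), each cube accounts for mass $O(H^{-3})$.
\end{proof}

\section{A fourth moment estimate}

The following proposition is the main step. It says that $W$ has a small fourth moment once a majorant coming from $\mu^\sharp$ is subtracted.

\begin{proposition}\label{prop:fourth}
There is an absolute constant $C_0\ge1$ with the following property. Put $h=\lambda^{C_0}/L$ and
\[
V(x,\zeta)=\lambda^{C_0}L\,\mu^\sharp\{g:|1-gx\cdot\zeta|\le h\},\qquad W_0=\max(|W|-V,0).
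\]
Then
\[
\int_{S^2}\int_\cZ W_0(x,\zeta)^4\,d\zeta\,d\sigma(x)\lessapprox\delta^3L^{1/2}.
\]
\end{proposition}

\begin{proof}
\textbf{Reduction to one chart.} By the invariance of $d\zeta$, it suffices to bound the integral of $W_0(x,e^{is}\zeta_0)^4$ over $S^2\times\T$, uniformly in $\zeta_0\in\cZ$. Let $\nu,\nu^\flat,\nu^\sharp$ be the images of $\mu,\mu^\flat,\mu^\sharp$ under the bi-Lipschitz map $g\mapsto g^{-1}\zeta_0$. Then
\[
W(x,e^{is}\zeta_0)=\int_\cZ\Phi(e^{is}x\cdot\zeta)\,d\nu(\zeta).
\]
We use two properties of these measures. First, $\nu^\flat$ satisfies the hypothesis of Lemma \ref{lem:mass}. Second, by the spectral gap and \eqref{eq:beamnorm},
\[
\int_{S^2}|W(x,e^{is}\zeta_0)|^2\,d\sigma(x)\ll\delta^2L^{1/2}\qquad\text{for every }s.
\]
Both properties persist when the measures are moved by an element of $G\times\T$. Finitely many translates of the image of $B_1$ cover $S^2\times\T$, so it is enough to work on $B_1$.

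Put $F=\int\varphi_\zeta\,d\nu(\zeta)$, so that
\begin{equation}\label{eq:energy}
\|F\|_{L^2(\R^3)}^2\ll\delta^2L^{1/2}.
\end{equation}
We shall write $F=F^\flat+F^\sharp$, up to a uniformly negligible error, where
\begin{equation}\label{eq:goalsharp}
|F^\sharp(Y)|\lessapprox L\,\nu^\sharp\{\zeta:|1-z_\zeta(Y)|\le\lambda^C/L\}\qquad(Y\in B_1)
\end{equation}
up to a negligible error, and
\begin{equation}\label{eq:goalflat}
\|F^\flat\|_4^4\lessapprox\delta^3L^{1/2}.
\end{equation}
This implies the proposition if $C_0$ is large enough.

\medskip\noindent\textbf{Decomposition into sectors.} For $\xi\in\Xi(\omega)$ we have
\[
\xi_1^2+\xi_2^2-\xi_3^2=(\xi\cdot e_1)(\xi\cdot e_3)+(\xi\cdot e_2)^2\ll\lambda^2L.
\]
So $\xi/|\xi|$ is within $O(\lambda^4/L)$ of the light cone. Its angle with the line $\R e_3(\omega)$ is $O(\lambda^2L^{-1/2})$.

Take $R=L/\lambda^5$. Then all the sets $\Xi(\omega)$ are covered by the boxes $\Lambda\theta$, where $\theta$ is as in Theorem \ref{thm:GWZ} and $\Lambda$ takes $O(\log L)$ real values with $L/\lambda\ll|\Lambda|\ll\lambda L$. Choose nonnegative bump functions $\kappa_{\Lambda,\theta}$, adapted to these boxes and supported in concentric boxes smaller by a constant factor. We arrange that their sum is at most $1$ everywhere and equals $1$ on every $\Xi(\omega)$.

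From now on we suppress $\Lambda$ and put $F_\theta=F*\check\kappa_\theta$. By Lemma \ref{lem:packet}, the difference $F-\sum_\theta F_\theta$ is uniformly negligible. By Plancherel, $\sum_\theta\|F_\theta\|_2^2\le\|F\|_2^2$.

After dilation, the envelopes of aperture $\alpha$ are translates of $(R/|\Lambda|)U(\omega_\tau,\alpha)$, and $\lambda^{-6}\ll R/|\Lambda|\ll1$. Let
\[
\mathcal P_\theta=(R/|\Lambda|)\,U(\omega_\theta,R^{-1/2})\subset\lambda^CU(\omega_\theta,L^{-1/2})
\]
be the box dual to $\Lambda\theta$. The kernel $\check\kappa_\theta$ has bounded $L^1$ norm and negligible mass outside $\lambda\mathcal P_\theta$.

Write $S_C(Y,\theta)=S_C(Y,\omega_\theta,L^{-1/2})$. By Lemma \ref{lem:packet} and \eqref{eq:boxes}, the function $\varphi_\zeta*\check\kappa_\theta$ is $O(L)$, and it is negligible at $Y$ unless $\zeta\in S_{C_1}(Y,\theta)$. Omitting negligible terms, here and below, we obtain
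\begin{equation}\label{eq:pointwise}
|F_\theta(Y)|\ll L\,\nu\big(S_{C_1}(Y,\theta)\big).
\end{equation}

\medskip\noindent\textbf{Sorting the wave packets.} Tile $\R^3$ by translates $\mathcal P$ of $\mathcal P_\theta$, with centres $Y_{\mathcal P}$. Choose a partition of unity $\psi_{\mathcal P}\ge0$ such that $\psi_{\mathcal P}$ decays rapidly away from $\mathcal P$ and $\widehat{\psi_{\mathcal P}}$ is supported in a small multiple of $\Lambda(\theta-\theta)$. The sum of $\psi_{\mathcal P}(Y)$ over the tiles with $Y\notin Y_{\mathcal P}+\lambda\mathcal P_\theta$ is negligible. There are constants $C_2,C_3$ such that the sets $S_{\mathcal P}=S_{C_2}(Y_{\mathcal P},\theta)$ satisfy
\[
S_{C_1}(Y,\theta)\subset S_{\mathcal P}\subset S_{C_3}(Y,\theta)\qquad\text{for }Y\in Y_{\mathcal P}+\lambda\mathcal P_\theta.
\]
Call $\mathcal P$ good if $\nu^\sharp(S_{\mathcal P})\le\nu^\flat(S_{\mathcal P})$, and put
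\[
F_\theta^\flat=F_\theta\sum_{\mathcal P\text{ good}}\psi_{\mathcal P},\qquad F_\theta^\sharp=F_\theta-F_\theta^\flat.
\]
Let $F^\flat$ and $F^\sharp$ be the sums of these functions over all sectors. The Fourier transform of $F^\flat_\theta$ is supported in $\Lambda\theta$. Since $|F_\theta^\flat|\le|F_\theta|$, the bound \eqref{eq:energy} gives
\begin{equation}\label{eq:energyflat}
\sum_\theta\|F^\flat_\theta\|_2^2\ll\delta^2L^{1/2}=H^{-4}L^{1/2}.
\end{equation}
For a good tile $\nu(S_{\mathcal P})\le2\nu^\flat(S_{\mathcal P})$, and for any other tile $\nu(S_{\mathcal P})\le2\nu^\sharp(S_{\mathcal P})$. So \eqref{eq:pointwise} gives
\begin{equation}\label{eq:sorted}
|F^\flat_\theta(Y)|\ll L\,\nu^\flat\big(S_{C_3}(Y,\theta)\big),\qquad|F^\sharp_\theta(Y)|\ll L\,\nu^\sharp\big(S_{C_3}(Y,\theta)\big).
\end{equation}

A given $\zeta$ satisfies the angular condition in $S_{C_3}(Y,\theta)$ for $\lessapprox1$ sectors. If $Y\in B_1$ and $\zeta\in S_{C_3}(Y,\theta)$, then $|1-z_\zeta(Y)|\lessapprox1/L$, by \eqref{eq:boxes} and Lemma \ref{lem:flat}(ii). Summing the second inequality of \eqref{eq:sorted} over $\theta$ proves \eqref{eq:goalsharp}.

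\medskip\noindent\textbf{The energy in an envelope.} Fix $\Lambda$. Let $U$ be an envelope with aperture $\alpha$, family $\tau$ and centre $Y_U$, and put $\mathcal E(U)=\int_U\sum_{\theta\in\tau}|F^\flat_\theta|^2$. We claim that
\begin{equation}\label{eq:density}
\mathcal E(U)/|U|\lessapprox H^{-2}=\delta.
\end{equation}
By \eqref{eq:sorted} and Lemma \ref{lem:mass} with aperture $L^{-1/2}$,
\[
\|F_\theta^\flat\|_\infty\lessapprox L\,(L^{-2}+L^{-1}H^{-1})\ll H^{-1}.
\]
Next we integrate the first inequality of \eqref{eq:sorted} over $U$ and sum over $\theta\in\tau$. Each $\zeta$ contributes for $\lessapprox1$ sectors and for a set of $Y$ of volume $\lessapprox L^{-3/2}$. By \eqref{eq:boxes} it contributes only if $\zeta\in S_{C_4}(Y_U,\omega_\tau,\alpha)$. Lemma \ref{lem:mass} gives
\[
\int_U\sum_{\theta\in\tau}|F_\theta^\flat|\lessapprox L^{-1/2}(\alpha^4+\alpha^2H^{-1}).
\]
Since $\alpha^3\lessapprox|U|$, the last two estimates imply
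\[
\frac{\mathcal E(U)}{|U|}\lessapprox\frac{\alpha}{HL^{1/2}}+\frac1{\alpha H^2L^{1/2}}.
\]
This proves \eqref{eq:density} for $L^{-1/2}\le\alpha\le L^{1/2}/H$. For $\alpha>L^{1/2}/H$ we use \eqref{eq:energyflat} instead:
\[
\frac{\mathcal E(U)}{|U|}\lessapprox\frac{L^{1/2}}{H^4\alpha^3}\le\frac1{HL}\le\frac1{H^2}.
\]

We now apply \eqref{eq:GWZ}, with $\epsilon=\eta$, for each of the $O(\log L)$ values of $\Lambda$. Together with \eqref{eq:energyflat} and \eqref{eq:density} it gives $\|F^\flat\|_4^4\lessapprox\delta\cdot\delta^2L^{1/2}$. This is \eqref{eq:goalflat}.
\end{proof}

\begin{remark}
We sort the wave packets of $F$, and do not simply replace $\mu$ by $\mu^\flat$, because $\mu^\flat$ need not inherit the spectral gap. The sorted function keeps both the energy bound of $\mu$ and the density bound of $\mu^\flat$.
\end{remark}

\section{A maximal estimate over all caps}\label{sec:max}

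For $|t|\le\pi$ define the dyadic piece
\begin{equation}\label{eq:EL}
E_L(x;y,t)=L^{-1/2}|\sin t|^{1/2}\sum_\ell\chi(\ell/L)e^{i\ell t}K_\ell(x,y).
\end{equation}

\begin{proposition}[The maximal estimate]\label{prop:max}
For $H\le L\le H^2$,
\[
\Big\|\sup_{y,t}|E_L(\,\cdot\,;y,t)|\Big\|_{L^2(S^2)}\lessapprox\delta^{3/4}.
\]
\end{proposition}

\begin{proof}
If $|\sin t|\le H/L$, the bound $|K_\ell|\le\delta$ already gives $E_L\ll\delta H^{1/2}=\delta^{3/4}$. Suppose that $|\sin t|>H/L$, and put $\zeta_v=e^{it}(y+iv)\in\cZ$. By \eqref{eq:laplace},
\[
E_L(x;y,t)=L^{-1/2}|\sin t|^{1/2}\int W(x,\zeta_v)\,dv.
\]
Let $h,V,W_0$ be as in Proposition \ref{prop:fourth}, and let $w(\zeta)$ be $L^2$ times the measure of $\{v:\varrho(\zeta_v,\zeta)\le h\}$. By Lemma \ref{lem:reproducing}, up to a negligible error,
\[
\int|W(x,\zeta_v)|\,dv\ll\int_\cZ w(\zeta)\big(W_0(x,\zeta)+V(x,\zeta)\big)\,d\zeta.
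\]

Since $|\zeta_v-\zeta_{v'}|=|v-v'|$, Lemma \ref{lem:geometry}(i) gives $\|w\|_\infty\ll L^2h^{1/2}\lessapprox L^{3/2}$ and $\|w\|_1\ll L^2h^2\lessapprox1$. Hence $\|w\|_{4/3}\lessapprox L^{3/8}$, and by H\"older's inequality
\[
\int_\cZ w(\zeta)W_0(x,\zeta)\,d\zeta\lessapprox L^{3/8}\|W_0(x,\cdot)\|_{L^4(\cZ)}.
\]

For the other term we apply parts (i) and (ii) of Lemma \ref{lem:geometry}, and then part (iii):
\begin{align*}
\int_\cZ w(\zeta)V(x,\zeta)\,d\zeta&\lessapprox L\int\mu^\sharp\{g:|1-gx\cdot\zeta_v|\le Ch\}\,dv\\
&\lessapprox\frac{L^{1/2}}{|\sin t|^{1/2}}\ \mu^\sharp\Big\{g:\big|d(gx,y)-|t|\big|\le\frac{\pi Ch}{|\sin t|}\Big\}.
\end{align*}
Here $h/|\sin t|\le\lambda^{C_0}/H$. So the last measure is $\lessapprox M(x)$, by Proposition \ref{prop:split}(ii). Altogether,
\[
\sup_{y,t}|E_L(x;y,t)|\lessapprox\delta^{3/4}+L^{-1/8}\|W_0(x,\cdot)\|_{L^4(\cZ)}+M(x).
\]
By Proposition \ref{prop:fourth}, the middle term has norm $\lessapprox\delta^{3/4}$ in $L^4(S^2)$, and hence in $L^2(S^2)$. The last term is bounded by Proposition \ref{prop:split}(iii).
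\end{proof}

\section{Smoothing and the almost-everywhere estimate}

\subsection{Proof of Theorem \ref{thm:general}}

Since $D_\mu\le1$, it suffices to show that $\|D_\mu\|_2\ll_\epsilon\delta^{3/4-\epsilon}$ whenever $\delta(\mu)\le\delta$ and $\delta>0$ is small in terms of $\epsilon$.

Put $\rho=\delta^{3/4}$. Let $\psi$ be a smooth probability density on $G$, supported within distance $\rho$ of the identity, with $\|\Delta_G^j\psi\|_1\ll_j\rho^{-2j}$. The Laplacian $\Delta_G$ acts by $-\ell(\ell+1)$ on the matrix coefficients of $\cH_\ell$. So the measure $\mu'=\psi*\mu$ satisfies $\delta(\mu')\le\delta$ and
\begin{equation}\label{eq:decay}
\|T_{\mu'}\|_{\cH_\ell\to\cH_\ell}\ll\delta\,(1+\rho\ell)^{-4}\qquad(\ell\ge1).
\end{equation}
Elements of the support of $\psi$ move each point of $S^2$ by at most $\rho$. Therefore
\[
T_{\mu'}\one_{C(y,r-\rho)}\le T_\mu\one_{C(y,r)}\le T_{\mu'}\one_{C(y,r+\rho)},
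\]
where a cap of negative radius is empty and a cap of radius larger than $\pi$ is $S^2$. It follows that $D_\mu\le D_{\mu'}+\rho$.

We may therefore replace $\mu$ by $\mu'$. Then
\[
T_\mu\one_{C(y,r)}(x)-\sigma(C(y,r))=\sum_{\ell\ge1}c_\ell(r)K_\ell(x,y),
\]
and the series converges absolutely. We insert Lemma \ref{lem:cap}. By \eqref{eq:decay}, its error term contributes $O(\delta\log(1/\delta))$. In the main term we use \eqref{eq:dyadic} and write the cosine as a sum of two exponentials. With $E_L$ defined by \eqref{eq:EL} for every $L\in\{1,2,4,\dots\}$, this gives
\[
D_\mu(x)\ll\delta\log(1/\delta)+\sum_L\sup_{y,t}|E_L(x;y,t)|.
\]

By \eqref{eq:decay} we always have $E_L\ll\delta L^{1/2}(1+\rho L)^{-4}$. So the range $L<H$ contributes $O(\delta^{3/4})$, and the range $L>H^2$ contributes $O(\delta)$. Proposition \ref{prop:max} applies to the remaining $O(\log(1/\delta))$ values of $L$, for which $\lambda\le\delta^{-\eta}$. Hence
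\[
\|D_\mu\|_2\ll_\eta\delta^{3/4-C\eta}\log(1/\delta).
\]
Taking $\eta$ small in terms of $\epsilon$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Fix $1/3\le\vartheta<3/8$ and put
\[
\mathcal B_k=\{x\in S^2:D_k(x)>N^{-\vartheta}\}.
\]
By \eqref{eq:ramanujan} and Theorem \ref{thm:general},
\begin{equation}\label{eq:meansquare}
\int_{S^2}D_k^2\,d\sigma\ll_{p,\epsilon}N^{-3/4+\epsilon}.
\end{equation}
Chebyshev's inequality gives $\sigma(\mathcal B_k)\ll N^{2\vartheta-3/4+\epsilon}$. Since $N\asymp p^k$, this is summable in $k$ for small $\epsilon$. By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many $\mathcal B_k$. Intersecting these sets of full measure along a sequence $\vartheta\to3/8$ gives $B_p$.

For the dimension bound, note that moving $x$ to $x'$ moves every point $\gamma x$ by $d(x,x')$. Changing the radius of a cap by this amount shows that $|D_k(x)-D_k(x')|\le d(x,x')$.

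Take a maximal $N^{-\vartheta}$-separated subset of $\mathcal B_k$. The open caps of radius $\frac12N^{-\vartheta}$ about its points are disjoint, and $D_k>\frac12N^{-\vartheta}$ on them. By \eqref{eq:meansquare} there are $O(N^{4\vartheta-3/4+\epsilon})$ such points. The caps of radius $N^{-\vartheta}$ about them cover $\mathcal B_k$. If $a>4-3/(4\vartheta)$, the series
\[
\sum_kN^{4\vartheta-3/4+\epsilon}N^{-a\vartheta}
\]
converges for small $\epsilon$. Hence $\limsup_k\mathcal B_k$ has $a$-dimensional Hausdorff measure zero. \qed

\section{Lower bounds for the discrepancy}

It remains to prove Theorem \ref{thm:omega}. Both examples are bounded perturbations of Haar measure, tested against a hemisphere. Let $J$ be a large integer. By Lemma \ref{lem:cap},
\begin{equation}\label{eq:signs}
c_{4j+1}(\pi/2)\gg J^{-1/2},\qquad-c_{4j+3}(\pi/2)\gg J^{-1/2}\qquad(J\le j<2J).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:omega}(a)]
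Let $\mathrm{ch}_\ell$ be the character of $\cH_\ell$. Its value at a rotation by the angle $\phi$ is $\sum_{|n|\le\ell}e^{in\phi}$, so $|\mathrm{ch}_{4j+1}-\mathrm{ch}_{4j+3}|\le4$. Therefore
\[
d\mu=\Big(1+\frac1{4J}\sum_{J\le j<2J}(\mathrm{ch}_{4j+1}-\mathrm{ch}_{4j+3})\Big)\,dm
\]
is a probability measure. By Schur orthogonality, $T_\mu$ acts on each $\cH_\ell$ occurring in this sum as the scalar $\pm1/(4J(2\ell+1))$. It annihilates every other $\cH_\ell$ with $\ell\ge1$. Thus $\delta(\mu)\asymp J^{-2}$. The signs agree with those in \eqref{eq:signs}, so for every $x$
\[
T_\mu\one_{C(x,\pi/2)}(x)-\frac12\gg J\cdot J^{-1/2}\cdot J^{-2}\asymp\delta(\mu)^{3/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:omega}(b)]
We have $(P_{\ell-1}-P_{\ell+1})(\cos r)=2c_\ell(r)\ll\ell^{-1/2}$. Fix $x\in S^2$. For a small absolute constant $c>0$,
\[
d\mu(g)=\Big(1+cJ^{-1/2}\sum_{J\le j<2J}(P_{4j+1}-P_{4j+3})(gx\cdot x)\Big)\,dm(g)
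\]
is a probability measure. The function $P_\ell(gx\cdot x)$ is the matrix coefficient of a unit vector in $\cH_\ell$. By Schur orthogonality, the corresponding operator has norm $1/(2\ell+1)$ on $\cH_\ell$ and vanishes on the other spaces. Thus $\delta(\mu)\asymp J^{-3/2}$. Finally,
\[
\int_G\one_{C(x,\pi/2)}(gx)\,P_\ell(gx\cdot x)\,dm(g)=\frac{c_\ell(\pi/2)}{2\ell+1}.
\]
By \eqref{eq:signs}, $D_\mu(x)\gg J^{-1/2}\cdot J\cdot J^{-3/2}\asymp\delta(\mu)^{2/3}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BoGa} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. \textbf{171} (2008), 83--121.

\bibitem{BG} J. S. Brauchart and P. J. Grabner, \emph{Distributing many points on spheres: minimal energy and designs}, J. Complexity \textbf{31} (2015), 293--326.

\bibitem{CD} D. Chatzakos and P. Dimakis, \emph{Square root cancellation in the hyperbolic lattice counting problem over cocompact groups}, arXiv:2609.33829.

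\bibitem{CDK} D. Chatzakos, P. Dimakis and C. Katsivelos, \emph{Pointwise improvement of the error term in the higher rank hyperbolic lattice counting problem}, arXiv:2610.16668.

\bibitem{CGT} L. Colzani, G. Gigante and G. Travaglini, \emph{Trigonometric approximation and a general form of the Erd\H os Tur\'an inequality}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1101--1123.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{GM} L. Guth and D. Maldague, \emph{Amplitude dependent wave envelope estimates for the cone in $\R^3$}, arXiv:2206.01093.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. (2) \textbf{192} (2020), 551--581.

\bibitem{Hum} P. Humphries, \emph{Distributing points on the torus via modular inverses}, arXiv:2003.09955.

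\bibitem{LPS1} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on the sphere I}, Comm. Pure Appl. Math. \textbf{39} (1986), S149--S186.

\bibitem{LPS2} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on $S^2$ II}, Comm. Pure Appl. Math. \textbf{40} (1987), 401--420.

\bibitem{PP} A. Pinochet Lobos and C. Pittet, \emph{The exact convergence rate in the ergodic theorem of Lubotzky Phillips Sarnak}, arXiv:1805.05261.

\bibitem{Sch} W. M. Schmidt, \emph{A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. \textbf{95} (1960), 516--529.

\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc. Colloq. Publ. 23, 1975.

\bibitem{Vos} M. Voskou, \emph{Square-root cancellation in three hyperbolic counting problems via maximal estimates}, arXiv:2611.26738.

\end{thebibliography}

\end{document}
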